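# Class numbers of norm one tori and simple principally polarized abelian varieties of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a finite field $\mathbb F_q$. We show that the number of simple ordinary principally polarized abelian varieties of dimension $g$ over $\mathbb F_q$ is asymptotic, as $g\to\infty$, to an explicit constant times $q^{g(g+1)/2}$. The proof averages class numbers of norm one tori over all Weil polynomials of degree $2g$. We also determine the limiting law of the Frobenius traces of these varieties, and prove the Cohen–Lenstra heuristics for their groups of rational points.

## 1. Introduction

Let $\mathcal A_g$ be the moduli stack of principally polarized abelian varieties of dimension $g$, and let $q$ be a power of a prime $p$. The *mass* of a set of points of $\mathcal A_g(\mathbb F_q)$ is the sum of $1/|\mathrm{Aut}(A,\lambda)|$ over its isomorphism classes. For fixed $g$ and $q\to\infty$, the mass of $\mathcal A_g(\mathbb F_q)$ is asymptotic to $q^{g(g+1)/2}$ by the Lang–Weil estimate. For fixed $q$ and $g\to\infty$ the Weil bounds give no such information, because the Betti numbers of $\mathcal A_g$ grow too fast.

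Lipnowski and Tsimerman [17] asked whether the prediction $q^{\dim\mathcal A_g}$ survives in the second limit. They showed that it fails for $\mathcal A_g$ as a whole: for most primes $p$ one has $\log|\mathcal A_g(\mathbb F_p)|\gg g^2\log g$. Under a conjecture on polarizations, they showed that the Cohen–Lenstra heuristics fail as well. Their excess points are powers of elliptic curves, so the question remained open for simple abelian varieties.

On the simple locus, to our knowledge, even the constant in the exponent was unknown. The number of isogeny classes is $q^{(1/4+o(1))g^2}$ by DiPippo and Howe [6] and by [17]. Lee [16] proved that the number of unpolarized abelian varieties over $\mathbb F_p$ lies between $p^{(1/2+o(1))g^2}$ and $p^{(45/4+o(1))g^2}$. For a single polarized isogeny class, Achter, Altuğ, Garcia and Gordon [2] gave a product formula extending that of Gekeler [10], and Guo, Sheu and Yu [11] gave a class number formula for each genus in it.

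We answer the question for simple ordinary abelian varieties, with an asymptotic formula. Let $\mathcal S_g(q)$ be the set of isomorphism classes of $(A,\lambda)\in\mathcal A_g(\mathbb F_q)$ such that $A$ is ordinary and simple over $\mathbb F_q$. Let $s_k\in\mathbb Z[a_1,\dots,a_k]$ be the $k$th power sum of the roots of $X^d+a_1X^{d-1}+\cdots$, where $d\ge k$. Put $\eta_k=1$ for even $k$ and $\eta_k=0$ for odd $k$, and define

$$
\Theta(q)=\lim_{r\to\infty}\sum_{a\in\mathbb Z^r}\prod_{k=1}^r\sqrt{\frac{k}{2\pi q^k}}\,
\exp\Big(-\frac{(s_k(a)+\eta_kq^{k/2})^2}{2kq^k}\Big).\tag{1.1}
$$

**Theorem 1.1.** *Fix $q$ and let $g\to\infty$.*

1. *The mass of $\mathcal S_g(q)$ is asymptotic to $\Theta(q)\,q^{g(g+1)/2}$.*
2. *We have $|\mathcal S_g(q)|\sim 2\,\Theta(q)\,q^{g(g+1)/2}$.*

By Poisson summation, the sum of the $k$th factor of (1.1) over $a_k$ differs from $1$ by at most $3e^{-2\pi^2q^k/k}$. Hence the limit exists, and $|\Theta(q)-1|<10^{-16}$ for every $q$. For $q\ge3$ the same computation gives

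$$|\Theta(q)-1-2e^{-2\pi^2q}|\le 4e^{-3\pi^2q}.$$

For example, $\Theta(3)-1\approx 3.8\cdot10^{-26}$. So the prediction $q^{\dim\mathcal A_g}$ is extremely accurate on this locus, but it is not exact.

The proof also gives the statistics of these varieties. For $b\in\mathbb Z^j$, let $\Theta(q;b)$ be the limit (1.1) with the sum restricted to $(a_1,\dots,a_j)=b$.

**Theorem 1.2.** *Fix $q$, choose $(A,\lambda)$ uniformly from $\mathcal S_g(q)$, and let $g\to\infty$.*

1. *The probability that the Weil polynomial of $A$ begins $X^{2g}+b_1X^{2g-1}+\dots+b_jX^{2g-j}$ tends to $\Theta(q;b)/\Theta(q)$.*
2. *Let $\ell\ne p$ be a prime and $G$ a finite abelian $\ell$-group. Let $\gamma$ be Haar distributed among the elements of $\mathrm{GSp}_{2g}(\mathbb Z_\ell)$ with multiplier $q$. Then*
$$\Pr\big(A(\mathbb F_q)[\ell^\infty]\simeq G\big)-\Pr\big(\mathrm{coker}(\gamma-1)\simeq G\big)\longrightarrow0.$$

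Part (2) is the Cohen–Lenstra heuristic in the random matrix form of Friedman and Washington [9] and Achter [1].

Both theorems rely on the following recent result, which is at present available as a preprint. It extends work of OpenAI [21]; see [7] for an account of the related theorem of Cureton and Thorner. We use it only in Lemma 3.5.

**Theorem 1.3** (Liu [18, Theorem 17.1]). *There is an absolute constant $\sigma_0<1$ such that no Dedekind zeta function vanishes in $\mathrm{Re}\,s>\sigma_0$.*

In Section 2 we write the mass of an isogeny class as an archimedean density times a product of local densities. Section 3 bounds the local densities uniformly in $g$, and Section 4 sums the archimedean density over all Weil polynomials. Theorem 1.1 is proved in Section 5 and Theorem 1.2 in Section 6.

Throughout, $g$ is large. The letters $C$ and $c$ denote positive constants that depend at most on $q$ and may change from line to line.

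## 2. Masses of isogeny classes

### 2.1. Weil polynomials

For $a\in\mathbb R^g$ put

$$f_a=X^{2g}+a_1X^{2g-1}+\dots+a_gX^g+qa_{g-1}X^{g-1}+\dots+q^g=X^gh_a(X+q/X).$$

The coefficients of the monic polynomial $h=h_a$ are obtained from $a$ by a unipotent triangular substitution over $\mathbb Z$. Let $\Omega$ be the set of $a$ for which the roots of $h$ are $2\sqrt q\cos\theta_j$ with $0<\theta_1<\dots<\theta_g<\pi$. We use $a$ and $\theta$ interchangeably as coordinates on $\Omega$. Put

$$
w=(2\pi)^{-g}\prod_{i<j}|2\cos\theta_i-2\cos\theta_j|\prod_j2\sin\theta_j,\qquad \omega(a)=q^{-g(g+1)/4}w,
$$

and put $\omega=0$ outside $\Omega$. By the Weyl integration formula, the eigenangles of a Haar distributed element of $\mathrm{USp}(2g)$ have the law

$$(2\pi)^gw^2\,d\theta=\omega(a)\,da.\tag{2.1}$$

Let $\mathcal W$ be the set of $a\in\Omega\cap\mathbb Z^g$ with $h_a$ irreducible and $p\nmid a_g$. By Honda–Tate theory, $\mathcal W$ indexes the simple ordinary isogeny classes of dimension $g$.

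### 2.2. Local masses

Put $D=x^2-4q$. Let $\mathfrak m=(\ell,\phi)$ be a maximal ideal of $\mathbb Z[x]$, of norm $N=N\mathfrak m$. Let $\chi(\mathfrak m)+1$ be the number of distinct roots of $X^2-xX+q$ in its residue field. Thus $\chi(\mathfrak m)=0$ exactly when $D\in\mathfrak m$, and

$$\sum_{N\mathfrak m=\ell}\chi(\mathfrak m)=-1\qquad(\ell\ne p).\tag{2.2}$$

For monic $h\in\mathbb Z_\ell[x]$, let $m=m(\mathfrak m)$ be the multiplicity of $\phi$ in $h\bmod\ell$. Let $\mu=\mu(\mathfrak m)\le m$ be the largest integer with $h\in\mathfrak m^\mu$.

Call $h$ *admissible* if it is separable and coprime to $D$ over $\mathbb Q_\ell$. Suppose that $h\in\mathfrak m$ is admissible and that $\mathfrak m\neq(p,x)$. Let $S_{\mathfrak m}$ be the localization of $\mathbb Z_\ell[x]/(h)$ at $\mathfrak m$, and put

$$R_{\mathfrak m}=S_{\mathfrak m}[F]/(F^2-xF+q),\qquad \bar F=x-F,\qquad K_{\mathfrak m}=R_{\mathfrak m}\otimes\mathbb Q.$$

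A *polarized lattice* is a pair $(\Lambda,\xi)$, where $\xi\in K_{\mathfrak m}^\times$ satisfies $\bar\xi=-\xi$, and $\Lambda\subset K_{\mathfrak m}$ is an $R_{\mathfrak m}$-lattice that is self-dual for $\mathrm{Tr}(\xi u\bar v)$. There are finitely many isomorphism classes. Let $U_{\mathfrak m}$ be the maximal compact subgroup of the norm one group of $K_{\mathfrak m}$, and put

$$M_{\mathfrak m}=\sum_{(\Lambda,\xi)}[U_{\mathfrak m}:\mathrm{Aut}(\Lambda,\xi)].$$

Let $M^0_{\mathfrak m}$ be the part of this sum with $\Lambda\simeq R_{\mathfrak m}$. The *local density* is

$$\nu_{\mathfrak m}=\Big(1-\frac{\chi(\mathfrak m)}{N}\Big)^{-1}\frac{M_{\mathfrak m}}{M^0_{\mathfrak m}}.$$

We put $\nu_{\mathfrak m}=1$ if $h\notin\mathfrak m$, and $\nu_{\mathfrak m}=0$ if $h\in\mathfrak m=(p,x)$. If $h$ has degree $g$ and is not admissible, we define $\nu_{\mathfrak m}$ using any admissible polynomial congruent to $h$ modulo $\ell^{g+1}$. This does not change $m$ or $\mu$.

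The different of $R_{\mathfrak m}$ is generated by $(F-\bar F)h'(x)$. So the classes with $\Lambda\simeq R_{\mathfrak m}$ are indexed by $S_{\mathfrak m}^\times/\mathrm{Nm}\,R_{\mathfrak m}^\times$. Let $\tilde R$ and $\tilde S$ be the normalizations of $R_{\mathfrak m}$ and $S_{\mathfrak m}$. The snake lemma for the norm maps gives

$$M^0_{\mathfrak m}=[\tilde S^\times:\mathrm{Nm}\,\tilde R^\times]\,\frac{[\tilde R^\times:R_{\mathfrak m}^\times]}{[\tilde S^\times:S_{\mathfrak m}^\times]}.\tag{2.3}$$

### 2.3. The mass formula

**Proposition 2.1.** *Let $a\in\mathcal W$. The principally polarized abelian varieties with Weil polynomial $f_a$ have mass*

$$e(a)\,q^{g(g+1)/2}\,\omega(a)\prod_{\mathfrak m}\nu_{\mathfrak m},$$

*where the product is ordered by norm and $0\le e(a)\le2$. If some odd prime divides $\mathrm{Res}(h,D)$ exactly once, then $e(a)=1$.*

*Proof.* Put $S=\mathbb Z[x]/(h)$ and $R=S[F]/(F^2-xF+q)$, with fraction fields $K^+\subset K$. By Deligne [5] and Howe [14], the varieties in question correspond to the global polarized $R$-lattices $(\Lambda,\xi)$ such that $\xi$ has a prescribed sign at each infinite place.

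Fix a local class at every $\mathfrak m$. By class field theory, this collection comes from a global lattice exactly when a product of local norm residue symbols equals $1$. In that case, by the Hasse norm theorem, the global classes form a principal homogeneous space under a class group of the norm one torus of $K/K^+$. By Shyr's formula [22], as applied in [11, Section 6.3], their mass is

$$\mathfrak M\prod_{\mathfrak m}[U_{\mathfrak m}:\mathrm{Aut}(\Lambda_{\mathfrak m},\xi_{\mathfrak m})],\qquad
\mathfrak M=\frac{h_K}{h_{K^+}\,2^{t-1}Q\,w_K}.$$

Here $t$ is the number of finite primes ramified in $K/K^+$, $Q$ is the Hasse unit index, and $w_K$ is the number of roots of unity in $K$. So the total mass is $\frac12e(a)\,\mathfrak M\prod M_{\mathfrak m}$ with $0\le e(a)\le 2$.

Suppose that an odd prime divides $\mathrm{Res}(h,D)$ exactly once. Then for some $\mathfrak m$ the extension $R_{\mathfrak m}/S_{\mathfrak m}$ is a ramified extension of discrete valuation rings. At this $\mathfrak m$ there are two local classes, with equal weights and opposite symbols. Hence $e(a)=1$.

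Let $\chi_K$ be the quadratic character of $K/K^+$, and write $\Delta$ for absolute values of discriminants. The analytic class number formula gives

$$\tfrac12\mathfrak M=2^{-t}(2\pi)^{-g}(\Delta_K/\Delta_{K^+})^{1/2}L(1,\chi_K).$$

In (2.3), the first factors have product $2^t$. Each unit index is the corresponding additive index times a quotient of Euler factors. Therefore

$$\tfrac12\mathfrak M\prod_{\mathfrak m\ni h}M^0_{\mathfrak m}=(2\pi)^{-g}(\Delta_R/\Delta_S)^{1/2}\prod_{\mathfrak m\ni h}\Big(1-\frac{\chi(\mathfrak m)}{N\mathfrak m}\Big)^{-1}.$$

Finally, $\Delta_R=\Delta_S^2\,|\mathrm{Res}(h,D)|$, so $(2\pi)^{-g}(\Delta_R/\Delta_S)^{1/2}=q^{g(g+1)/2}\omega(a)$. ∎

## 3. Local densities

### 3.1. Orbital integrals

Let $O$ be a finite unramified extension of $\mathbb Z_\ell$ with residue field of order $N$. Let $\mathbf G$ be a split reductive group over $O$, and let $\gamma\in\mathbf G(O)$ be strongly regular semisimple. Define $I_{\mathbf G}(\gamma)$ to be the stable orbital integral of $1_{\mathbf G(O)}$ at $\gamma$, multiplied by the square root of the absolute value of the Weyl discriminant. Here $\mathbf G(O)$ has volume $1$, and the centralizer carries the measure $|\bigwedge d\log\chi_i|$ for a basis $\chi_i$ of its geometric characters.

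We use the following known facts.

**(a)** If the derived group of $\mathbf G$ is simply connected, then $I_{\mathbf G}$ is the density of the image of the Haar probability measure of $\mathbf G(O)$ in the Steinberg quotient. This is the Weyl integration formula; see [8, §3].

**(b)** If $\mathbf G$ is the quotient of $\mathbf G'$ by a central $\mathbb G_m$, or the kernel of a surjection $\mathbf G'\to\mathbb G_m$, then $I_{\mathbf G}=(1-1/N)I_{\mathbf G'}$.

**(c)** If $\gamma\in\mathbf M(O)$ for a Levi subgroup $\mathbf M$, then $I_{\mathbf G}(\gamma)=I_{\mathbf M}(\gamma)$. This is parabolic descent.

**(d)** If $\mathbf E$ is a split endoscopic group of $\mathbf G$ and $\gamma'\in\mathbf E(O)$ matches $\gamma$, then $I_{\mathbf E}(\gamma')\le I_{\mathbf G}(\gamma)$. This follows by taking absolute values in the fundamental lemma, which holds in every residue characteristic [20, 24, 12].

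Suppose that $\ell\ne p$. An element of $\mathrm{GSp}_{2d}(O)$ with multiplier $q$ has characteristic polynomial $X^dh(X+q/X)$, and we call $h$ its *trace polynomial*. Let $\rho(h)$ be the density of the trace polynomial of a Haar distributed element with multiplier $q$. By (a), $\rho=(1-1/N)I_{\mathrm{GSp}}$.

**(e)** The function $\rho$ extends continuously to all monic $h\in O[x]$ of degree $d$. Indeed, the Steinberg map is flat and its fibres have rational singularities [23, 13]. By Aizenbud and Avni [3], such a map sends a locally constant, compactly supported density to a continuous density.

For a monogenic $O$-order $B$ put $Z(B)=\sum_I|B/I|^{-1}$, summed over the ideals of finite index. Part (1) of the next lemma is a variant of the computations in [2].

**Lemma 3.1.**

1. *For $\ell\ne p$ and admissible $h$ we have $\rho(h)=\prod_{\mathfrak m}\nu_{\mathfrak m}$, where $\mathfrak m$ runs over the maximal ideals of $O[x]/(h)$.*
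2. *For regular semisimple $\beta\in\mathrm{GL}_d(O)$ we have $I_{\mathrm{GL}_d}(\beta)=Z(O[\beta])$.*
3. *If $h\in\mathfrak m$ and $\chi(\mathfrak m)=1$, then $\nu_{\mathfrak m}=Z(S_{\mathfrak m})$.*

*Proof.* (1) The stable orbital integral is a constant times $\prod M_{\mathfrak m}$. The elements that are cyclic modulo $\ell$ contribute the same constant times $\prod M^0_{\mathfrak m}$. So it suffices to compute the density of the cyclic elements.

Write $S=O[x]/(h)$ and $R=S[F]=O[F]$. Modulo $\ell^k$, a cyclic element with trace polynomial $h$ amounts to a perfect alternating form $\lambda(u\bar v)$ on $R/\ell^k$. The linear form $\lambda$ kills all norms, and these span $S$. So the perfect forms are a torsor under $(S/\ell^k)^\times$. The proportion of such elements is therefore

$$\frac{|(S/\ell^k)^\times|}{|(R/\ell^k)^\times|}=N^{-kd}\prod_{\mathfrak m}\Big(1-\frac{\chi(\mathfrak m)}{N\mathfrak m}\Big)^{-1}.$$

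(2) Put $B=O[\beta]$, and give $B$ additive volume $1$. The same argument shows that $I_{\mathrm{GL}_d}(\beta)=\sum_\Lambda\mathrm{vol}(\mathrm{Aut}\,\Lambda)^{-1}$, summed over classes of fractional ideals. The ideals isomorphic to $\Lambda$ contribute

$$\mathrm{vol}(\Lambda)\,\mathrm{vol}(B:\Lambda)/\mathrm{vol}(\mathrm{Aut}\,\Lambda)$$

to $Z(B)$. The numerator is $1$ because $B$ is Gorenstein.

(3) Here $R_{\mathfrak m}=S_{\mathfrak m}\times S_{\mathfrak m}$, and polarized lattices correspond to fractional $S_{\mathfrak m}$-ideals. Since $\mathrm{vol}(S_{\mathfrak m}^\times)=1-1/N\mathfrak m$, the computation in (2) applies. ∎

**Corollary 3.2.** *For every prime $\ell$, the mean of $\prod_{\mathfrak m\mid\ell}\nu_{\mathfrak m}$ over the monic polynomials of degree $g$ in $\mathbb Z_\ell[x]$ is $1$.*

*Proof.* For $\ell\ne p$ the product is the probability density $\rho$. For $\ell=p$, every $\mathfrak m\ne(p,x)$ has $\chi(\mathfrak m)=1$. So the product is the density of the characteristic polynomial on $\mathrm{GL}_g(\mathbb Z_p)$. ∎

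### 3.2. Estimates for general linear groups

Yun [25] bounded $Z(B)$ in terms of the discriminant of $B$. We need bounds that are independent of the discriminant.

**Lemma 3.3.** *Let $\varphi\in O[X]$ be monic and separable, with $\varphi\equiv X^d\pmod\ell$. Let $\mu$ be its order at $(\ell,X)$, and put $B=O[X]/(\varphi)$. Then $Z(B)\le(Cd)^{C\mu}$. If $N\ge32$, then also $Z(B)\le\exp(100d/N)$.*

*Proof.* Let $\lambda$ be a partition with $j\le d$ parts, and put $V=\bigoplus O/\ell^{\lambda_i}$. An ideal $I$ with $B/I\simeq V$ arises from $|\mathrm{Aut}\,V|$ pairs $(T,v)$, where $T\in\mathrm{End}\,V$, $\varphi(T)=0$, and $v$ is a cyclic vector. Also $|\mathrm{End}\,V|\le4^j|\mathrm{Aut}\,V|$. So these ideals contribute at most $4^jP_\lambda$ to $Z(B)$, where $P_\lambda$ is the probability that $\varphi(T)=0$ for a uniform $T$.

If $\varphi(T)=0$, then $T$ is nilpotent on $V/\ell V$. Hence $P_\lambda\le N^{-j}$.

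For a second bound, represent $T$ by a random matrix $Y$ over $O$ with independent entries and Haar distributed diagonal. If $\varphi(T)=0$, then $\ell^{|\lambda|}$ divides

$$\det\varphi(Y)=\prod_{\varphi(\alpha)=0}\det(Y-\alpha).$$

We have $\int_O|u-z|^{-1/2}du\le2$ for every $z\in\overline{\mathbb Q}_\ell$. Integrating over one diagonal entry at a time gives $\mathbb E|\det(Y-\alpha)|^{-1/2}\le2^j$. The inequalities of Hölder and Markov then give $P_\lambda\le2^jN^{-|\lambda|/2d}$.

Take the geometric mean of the two bounds, with weight $1/\log_2N$ on the second. This gives

$$4^jP_\lambda\le(16/N)^j\,2^{-|\lambda|/2d}.\tag{3.1}$$

For $N\ge32$ it follows that

$$Z(B)\le\prod_{i\ge1}\Big(1-\frac{16}{N}\,2^{-i/2d}\Big)^{-1}\le\exp(100d/N).$$

For the first assertion we may assume that $\varphi$ is irreducible, by (c) and Lemma 3.1(2) applied to $\beta=1+X$. Then the Newton polygon of $\varphi$ has one slope. So for $z=\ell$ or $z=X$, the image of $\varphi$ has valuation $\mu$ in the discrete valuation ring $O[[X]]/(z)$.

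Let $I\ni\varphi$ be an ideal of $O[[X]]$ of colength $k$. Put $I_i=(I:z^i)$, and let $d_i$ be the colength of $I_i+(z)$. The $d_i$ form a partition of $k$ with parts at most $\mu$. We have $I=zI_1+(u)$, where $u\in I_1$ has a prescribed image modulo $z$. Given $I_1$ and $d_0$, there are at most $|I_2/I_1|=N^{d_1}$ choices of $u$ modulo $zI_1$.

By induction there are at most $(k+1)^\mu N^k$ such ideals. By (3.1), the colengths $k\ge Cd^3$ contribute at most $1$ to $Z(B)$. Summing over the smaller $k$ finishes the proof. ∎

### 3.3. Estimates for symplectic groups

**Proposition 3.4.** *Let $h\in\mathfrak m\ne(p,x)$ and $N=N\mathfrak m$.*

1. *If $m=1$ and $\chi(\mathfrak m)\ne0$, then $M_{\mathfrak m}=M_{\mathfrak m}^0$.*
2. *We have $1\le M_{\mathfrak m}/M_{\mathfrak m}^0\le(Cm)^{C\mu}$.*
3. *If $N\ge32$, then $M_{\mathfrak m}/M^0_{\mathfrak m}\le\exp(Cm/N)$.*

*Proof.* In case (1) the order $R_{\mathfrak m}$ is maximal, so every lattice is free. If $\chi(\mathfrak m)=1$, then (2) and (3) follow from Lemmas 3.1(3) and 3.3.

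Assume now that $\chi(\mathfrak m)\ne1$, so that $\ell\neq p$. Let $O$ have the same residue field as $\mathfrak m$. Then $S_{\mathfrak m}=O[x]/(h_1)$ with $\deg h_1=m$. Polarized lattices over $O$ and over $\mathbb Z_\ell$ are the same, so $\nu_{\mathfrak m}=\rho(h_1)$. The local ring $R_{\mathfrak m}=O[F]$ has rank $2m$ and multiplicity at most $2\mu$. By Lemma 3.3 it suffices to prove that

$$\rho(h_1)\le(1+C/N)\,Z(R_{\mathfrak m}).\tag{3.2}$$

*Step 1. There are a monic $u\in O[x]$ of degree at most $3$ with $\rho(u)\le 1+C/N$, and a split even unimodular $O$-lattice $L$, such that some $\gamma_2\in\mathrm{GSO}(L)$ has multiplier $q$ and trace polynomial $h_1u$.*

For monic $P\in O[x]$, give $R_P=O[x,F]/(P,F^2-xF+q)$ the quadratic form

$$Q_P(v)=\sum_{P=0}\mathrm{res}\,\frac{v\bar v\,dx}{P}.$$

The element $F$ is a proper similitude with multiplier $q$, and the dual lattice is $(F-\bar F)^{-1}R_P$. If $\chi(\mathfrak m)=-1$, then $R_{h_1}$ is even unimodular, and we put $u_1=1$.

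If $\chi(\mathfrak m)=0$, let $D_1$ be the monic factor of $D$ over $O$ whose roots reduce to the root of $h_1\bmod\ell$. It is linear for odd $\ell$, and equals $D$ for $\ell=2$. Let $u_1$ be the monic polynomial of degree $\deg D_1$ with $u_1\equiv-h_1\pmod{D_1}$.

The sum of all finite residues of $v\bar v\,dx/(DP)$ lies in $O$. So for $P=h_1$ and $P=u_1$ we have

$$Q_P\Big(\frac{v}{F-\bar F}\Big)\equiv\sum_{D_1=0}\mathrm{res}\,\frac{v\bar v\,dx}{DP}\pmod O.$$

Thus $R_{h_1}$ and $R_{u_1}$ have the same discriminant module, with opposite quadratic forms. Gluing along the diagonal gives an $F$-stable even unimodular lattice.

In either case, if the lattice obtained is not split, we add the binary lattice $R_{x-x_1}$, where $x_1\in O$ is chosen so that $X^2-x_1X+q$ is irreducible modulo $\ell$. This gives $L$, with $u=u_1$ or $u=u_1\cdot(x-x_1)$.

If $\mathfrak m=(2,x)$, then $\rho(u)\le C$ by (e) and compactness. Otherwise $u$ is a product of linear factors that are coprime modulo $\ell$. Since $\mathrm{GSp}_2=\mathrm{GL}_2$, Lemmas 3.1 and 3.3 give $\rho(u)\le1+C/N$.

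*Step 2. For strongly regular $\gamma_2'\equiv\gamma_2\pmod\ell$ we have $I_{\mathrm{GSO}(L)}(\gamma_2')\ge(1+1/N)^{-C}$.*

By (b) we may pass to a central extension $\mathbf G$ by $\mathbb G_m$ with simply connected derived group. Let $r$ be its rank, and consider the Steinberg fibre through the reduction of a lift of $\gamma_2'$.

By [23], the regular elements of this fibre form one geometric conjugacy class, and the Steinberg map is smooth at them. Their connected centralizers are commutative of dimension $r$. The toric parts have dimension at most $C$, because $\gamma_2'$ has at most four distinct eigenvalues modulo $\ell$.

By Lang's theorem, the class has at least $|\mathbf G(O/\ell)|\,N^{-r}(1+1/N)^{-C}$ rational points. The claim follows from (a) and Hensel's lemma.

*Step 3. Conclusion.*

Let $\mathbf E$ be the group of pairs in $\mathrm{GSp}_{2m}\times\mathrm{GSO}(L)$ with equal multipliers. It is an endoscopic group of $\mathrm{GSp}_{2m+\mathrm{rank}\,L}$; see [19]. Let $\gamma_1\in\mathrm{GSp}_{2m}(O)$ have multiplier $q$ and trace polynomial $h_1$. Let $\gamma_2'$ be a generic element near $\gamma_2$ with multiplier $q$, and let $h_2$ be its trace polynomial.

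By (b), (d) and Step 2 we have $\rho(h_1)\le(1+C/N)\rho(h_1h_2)$. Letting $\gamma_2'\to\gamma_2$ and using (e), we get

$$\rho(h_1)\le(1+C/N)\,\rho(h_1^2u).$$

On the other hand, $h_1^2u$ is a limit of trace polynomials of regular elements of the Levi subgroup $\mathrm{GL}_{2m}\times\mathrm{GSp}_{2\deg u}$, with first components tending to $F$. By (c), (e) and Lemma 3.1(2), we have $\rho(h_1^2u)=Z(R_{\mathfrak m})\rho(u)$. This proves (3.2). ∎

### 3.4. Truncation of the product

**Lemma 3.5.** *There is a constant $C_0\ge10$ such that, with $y=g^{C_0}$, we have $\prod_{N\mathfrak m>y}\nu_{\mathfrak m}=1+o(1)$ uniformly for $a\in\mathcal W$.*

*Proof.* We have $\log\Delta_R=O(g^2)$, so $O(g^2)$ primes divide $\Delta_R$. Above all other primes, the $\nu_{\mathfrak m}$ are the Euler factors of $L(1,\chi_K)$. By Proposition 3.4(3), the logarithm of the product is

$$\sum_{N\mathfrak p>y}\frac{\chi_K(\mathfrak p)}{N\mathfrak p}+O(g^3/y).$$

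By Theorem 1.3, the entire function $L(s,\chi_K)$ has no zeros in $\mathrm{Re}\,s>\sigma_0$. Fix $\sigma_1\in(\sigma_0,1)$. The usual partial fraction expansion [15, Chapter 5] gives $L'/L\ll g^2\log(2+|s|)$ on $\mathrm{Re}\,s=\sigma_1$. Shifting the contour in Perron's formula yields

$$\sum_{N\mathfrak p\le T}\chi_K(\mathfrak p)\log N\mathfrak p\,\log(T/N\mathfrak p)\ll g^2T^{\sigma_1}.$$

At most $g$ primes have a given norm. So differencing and partial summation give $\sum_{N\mathfrak p>y}\chi_K(\mathfrak p)/N\mathfrak p\ll g^2y^{-c}$. ∎

## 4. The archimedean density

Put $n=\lfloor g/100\rfloor$ and $H=\lfloor2^{g/4}\rfloor$. We partition $\mathbb Z^g$ into *blocks*. In a block, $a_1,\dots,a_{g-n}$ are fixed, and each of the last $n$ coordinates runs over an interval $[jH,(j+1)H)$. Let $\omega^+(B)$ and $\omega^-(B)$ be the maximum and minimum of $\omega$ on the block $B$.

**Proposition 4.1.** *Both sums $\sum_B|B|\,\omega^\pm(B)$ tend to $\Theta(q)$. Restricted to the blocks with $(a_1,\dots,a_j)=b$, they tend to $\Theta(q;b)$.*

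### 4.1. Well-spaced angles

Put $t_k=q^{-k/2}s_k(a)$, so that $t_k=2\sum_j\cos k\theta_j$ on $\Omega$. Newton's identities give

$$t_k=-kq^{-k/2}a_k+(\text{a polynomial in }a_1,\dots,a_{k-1}).\tag{4.1}$$

The *gaps* of $\theta$ are $\gamma_j=\theta_{j+1}-\theta_j$ for $0\le j\le g$, where $\theta_0=0$ and $\theta_{g+1}=\pi$. Put $\delta=g^{-20}$ and

$$\mathcal D=\sup_J\Big|\#\{j:\theta_j\in J\}-\frac{g|J|}\pi\Big|,\qquad\Gamma=\sum_j\log^+\frac{\delta}{\gamma_j},$$

where $J$ runs over the subintervals of $[0,\pi]$. For $i=1,\dots,4$, let $\Omega_i$ be the subset of $\Omega$ on which $\mathcal D+\Gamma\le i\,g^{0.51}$.

Up to a constant, $w=\prod_\alpha\sin\alpha$, where $\alpha$ runs over the $g^2$ linear forms $\theta_j$ and $(\theta_j\pm\theta_i)/2$ with $i<j$. Both $\alpha$ and $\pi-\alpha$ are non-negative combinations of gaps. Hence:

$(*)$ If every gap changes by a factor $1+O(g^{-3})$, then $w$ changes by a factor $1+o(1)$, and $\mathcal D+\Gamma$ changes by $O(1)$.

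**Lemma 4.2.** *We have $w\le g^{Cg}$ on $\Omega$, and $w\le\exp(-g^{1.01})$ if $\mathcal D\ge\frac12g^{0.51}$. The complement of $\Omega_1$ has measure at most $\exp(-g^{1/5})$ for (2.1).*

*Proof.* Let $z_1,\dots,z_{2g}$ be the numbers $e^{\pm i\theta_j}$. Then $w^4\le\prod_{j\ne l}|z_j-z_l|$. For $|z|=1$ we have $|1-z|\le e^{1/2g}|1-e^{-1/g}z|$. Expanding the logarithm gives

$$4\log w\le Cg\log g-e^{-1}\sum_{k\le g}t_k^2/k.$$

By the Erdős–Turán and Cauchy–Schwarz inequalities,

$$\mathcal D\ll1+\Big(\log g\sum_{k\le g}t_k^2/k\Big)^{1/2}.$$

This proves the bounds on $w$.

The law (2.1) is determinantal, with kernel at most $g$ on the diagonal. So its $k$-point correlation functions are at most $g^k$. The probability of a gap below $u$ is therefore $O(g^2u)$. The probability of at least $2s+2$ gaps below $\delta$ is at most $(Cg^2\delta)^s$, since $s$ of them join disjoint pairs of angles.

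If all gaps exceed $\exp(-g^{1/4})$ and fewer than $g^{1/4}$ are below $\delta$, then $\Gamma\le g^{1/2}$. The last assertion follows. ∎

Put $\|a\|=\sum_kq^{-k/2}|a_k|$.

**Lemma 4.3.** *Let $a\in\Omega_i$ with $i\le3$, and let $\|a'-a\|\le\exp(-g^{0.52})$. Then $a'\in\Omega_{i+1}$ and $\omega(a')=(1+o(1))\omega(a)$.*

*Proof.* Put $P(\vartheta)=q^{-g/2}h_a(2\sqrt q\cos\vartheta)$, so that $|P(\vartheta)|=\prod_l|e^{i\vartheta}-z_l|$. Replacing $a$ by $a'$ changes $P$ by at most $2\|a'-a\|$.

Put $\kappa=\exp(-g^{0.515})$. Every gap is at least $\delta e^{-\Gamma}\ge g^3\kappa$. So $P$ has opposite signs at $\theta_j-\kappa$ and $\theta_j+\kappa$.

Let $\vartheta$ be one of these points, and let $d_l$ be the angular distance from $e^{i\vartheta}$ to $z_l$. Then

$$\log|P(\vartheta)|\ge\sum_l\log\Big(2\sin\frac{\max(d_l,\delta)}2\Big)-\sum_l\log^+\frac\delta{d_l}.$$

The function in the first sum has non-negative mean and total variation $O(\log g)$ on the circle. So the first sum is at least $-C\mathcal D\log g$, by Koksma's inequality.

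In the second sum, the two neighbours of $e^{i\vartheta}$ contribute at most $2\log(1/\kappa)$. Every other $d_l$ is at least the gap next to $z_l$ on the side of $e^{i\vartheta}$, so the remaining terms contribute at most $2\Gamma$.

Hence $|P(\vartheta)|\ge\kappa^3$. The perturbed polynomial therefore has a root within $\kappa$ of each $\theta_j$, and $(*)$ applies. ∎

### 4.2. Two flows

Put $k_0=\lfloor g^{0.53}\rfloor$ and $\mathbf t=(t_1,\dots,t_{k_0})$. For $\tau\in\mathbb R^{k_0}$ define the fibre integral

$$P_i(\tau)=\int_{\Omega_i\cap\{\mathbf t=\tau\}}(2\pi)^gw^2\,\frac{d\theta}{d\mathbf t}.$$

**Lemma 4.4.** *The map $\mathbf t$ is a submersion on $\Omega_4$. If $i\le2$ and $|\sigma|_\infty\le\exp(-g^{0.06})$, then $P_i(\tau)\le(1+o(1))P_{i+1}(\tau+\sigma)$, uniformly in $\tau$ and $\sigma$.*

*Proof.* Let $\theta\in\Omega_4$, and let $v$ be a sine polynomial of degree at most $k_0$. Put $m_0=\lfloor g^{0.05}\rfloor$. We first show that

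$$\max_j|v(\theta_j)|\ge g^{-Cm_0}\sup|v|.\tag{4.2}$$

Choose an interval $J\subset[0,\pi]$ of length $5\pi g^{-0.49}$ containing a maximum point of $|v|$. It contains at least $g^{0.51}$ angles. By averaging, the gaps inside some run of $m_0$ consecutive angles in $J$ contribute at most $8m_0$ to $\Gamma$. Lagrange interpolation at this run gives

$$\sup|v|\le m_0\,\delta^{-m_0}e^{8m_0}\max_j|v(\theta_j)|+\frac{(k_0|J|)^{m_0}}{m_0!}\sup|v|,$$

where the remainder is bounded by Bernstein's inequality. Since $k_0|J|=O(g^{0.04})$, the last coefficient is less than $1/2$. This proves (4.2).

Let $Y=(-2k\sin k\theta_j)_{k,j}$ be the Jacobian matrix of $\mathbf t$. By (4.2) and Parseval's identity, $YY^{T}\ge g^{-Cm_0}$ on $\Omega_4$. So $\mathbf t$ is a submersion there.

Consider the vector field $V=Y^T(YY^T)^{-1}\sigma$. Along it, $\mathbf t$ moves with constant velocity $\sigma$. On $\Omega_4$ its divergence is at most $g^{Cm_0}|\sigma|_\infty=o(1)$ in absolute value. At each point, its components are the values at the $\theta_j$ of a sine polynomial whose derivative is $O(g^{-3})$.

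So in unit time every gap changes by a factor $1+O(g^{-3})$. By $(*)$, the flow starting in $\Omega_i$ stays in $\Omega_{i+1}$, and it changes $w^2\,d\theta$ by a factor $1+o(1)$. It maps the fibre over $\tau$ injectively into the fibre over $\tau+\sigma$. ∎

To treat lattice points with very small gaps, we use a variant of the heat flow on polynomials with real roots.

**Lemma 4.5.** *There is an affine map $\Phi:\mathbb R^g\to\mathbb R^g$ with the following properties.*

1. *The $k$th coordinate of $\Phi a$ depends only on $a_1,\dots,a_k$.*
2. *We have $\|\Phi(0)\|=O(g^{-8})$, and the linear part of $\Phi$ is $1+O(g^{-8})$ in the operator norm of $\|\cdot\|$.*
3. *If $a\in\Omega$, then $\Phi a\in\Omega$, $\omega(\Phi a)\ge\omega(a)$, and $\Gamma(\Phi a)=0$.*

*Proof.* Let $P$ be the cosine polynomial from the proof of Lemma 4.3. Let $\Phi$ be the map at time $s=g^{-10}$ of the equation

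$$\partial_sP=-\big(\partial_\vartheta^2+\cot\vartheta\,\partial_\vartheta+g(g+1)\big)P.$$

This equation is triangular and preserves the leading coefficient. The operator has norm $O(g^2)$ on cosine polynomials of degree at most $g$, for the $\ell^1$ norm of the coefficients. This gives (1) and (2).

Put $U=\log w$. Differentiating $P(\theta_j)=0$ shows that the roots move by $\dot\theta=2\nabla U$. The function $U$ is concave and has compact superlevel sets. So the flow stays in $\Omega$, $U$ increases, and $|\nabla U|$ decreases.

Put $\theta^*_j=\pi j/(g+1)$, and let $\gamma$ be the least gap of $\theta$. Every $\alpha(\theta^*)$ lies in $[1/g,\pi-1/g]$. Therefore

$$\langle\nabla U,\theta^*-\theta\rangle=\sum_\alpha\big(\alpha(\theta^*)-\alpha(\theta)\big)\cot\alpha(\theta)\ge\frac1{2g\gamma}-g^2.\tag{4.3}$$

The left side equals $-\frac14\frac d{ds}|\theta-\theta^*|^2$. So it is $O(g^{11})$ at some time $s\le g^{-10}$. At that time $\gamma\gg g^{-12}$, and hence $|\nabla U|\ll g^{13.5}$. This bound persists until $s=g^{-10}$, where (4.3) gives $\gamma\gg g^{-15}$. ∎

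### 4.3. Proof of Proposition 4.1

Write $a=(a',a'')$, where $a'$ consists of the first $k_0$ coordinates. Let $\Psi$ be either the identity or $\Phi$. We claim that

$$\sum_{a'\in\mathbb Z^{k_0}}\int(\omega1_{\Omega_2})(\Psi(a',a''))\,da''\longrightarrow\Theta(q).\tag{4.4}$$

The vector $\tau(a')=\mathbf t(\Psi a)$ depends only on $a'$. By (4.1), when $a_k$ varies and the earlier coordinates are fixed, $\tau_k$ runs over a progression with step $d_k=(1+O(g^{-8}))kq^{-k/2}$. Also $\det\Psi=1+o(1)$. So the sum in (4.4) equals

$$(1+o(1))\,d_1\cdots d_{k_0}\sum_{a'}P_2(\tau(a')).$$

Put $r=\lfloor g^{0.07}\rfloor$ and $\epsilon=\exp(-g^{0.08})$. Average Lemma 4.4 over

$$\sigma\in[0,\epsilon)^r\times\prod_{r<k\le k_0}[0,d_k).$$

The translates of this box by the $\tau(a')$ are disjoint, and they tile the last $k_0-r$ directions. So, up to factors $1+o(1)$, the sum in (4.4) lies between the values for $i=1$ and $i=3$ of

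$$\frac{d_1\cdots d_r}{\epsilon^r}\sum_{a_1,\dots,a_r}\Pr\big(\theta\in\Omega_i,\ \ 0\le t_k-\tau_k<\epsilon\ \text{ for }k\le r\big).\tag{4.5}$$

We use the theorem of Courteaut and Johansson [4] in the following form. For our $r$, the law of $(t_1,\dots,t_r)$ is within $\exp(-g^{1/3})$, in total variation, of the law of independent Gaussians with means $-\eta_k$ and variances $k$. Let $\psi_k$ be their densities.

The events in (4.5) are disjoint, and the prefactor is $O(\exp(g^{0.15}))$. By Lemma 4.2, we may drop the condition $\theta\in\Omega_i$ and pass to the Gaussian law, with a total error $o(1)$. What remains is the average over $\sigma\in[0,\epsilon)^r$ of

$$\sum_{a_1,\dots,a_r}\ \prod_{k\le r}d_k\,\psi_k(\tau_k+\sigma_k).$$

By Poisson summation, the sum of the $k$th factor over $a_k$ is $1+O(e^{-q^k/k})$, uniformly in the earlier coordinates. So we may replace $r$ by a fixed $r_1$, with an error that tends to $0$ as $r_1\to\infty$. On the first $r_1$ coordinates, $\Psi$ tends to the identity and the Gaussian sums converge uniformly. This proves (4.4).

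For a block $B$, let $B^\flat$ be the set of real points that have the same $a'$ as $B$ and whose integer part lies in $B$. These sets tile $\mathbb Z^{k_0}\times\mathbb R^{g-k_0}$. The set $B^\flat$ has volume $|B|$ and diameter at most $\exp(-cg^{0.53})$ for $\|\cdot\|$.

If $B^\flat$ meets $\Omega_2$, Lemma 4.3 gives $|B|\,\omega^-(B)\ge(1-o(1))\int_{B^\flat}\omega$. So (4.4) for the identity yields

$$\sum_B|B|\,\omega^-(B)\ge\Theta(q)-o(1).$$

Now let $\omega^+(B)=\omega(a_B)>0$. If $\Phi a_B\in\Omega_1$, then Lemmas 4.5 and 4.3 give

$$|B|\,\omega^+(B)\le(1+o(1))\int_{B^\flat}(\omega1_{\Omega_2})\circ\Phi.$$

By (4.4), these blocks contribute at most $\Theta(q)+o(1)$.

For the other blocks we have $\mathcal D(\Phi a_B)>g^{0.51}$, so

$$\omega^+(B)\le q^{-g(g+1)/4}\exp(-g^{1.01}).$$

Moving from $a_B$ to another point of $B$ changes each $t_k$ with $k\le g$ by at most

$$gnHq^{-(g-n)/2}\binom{2g+n}{n}=o(1).$$

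Indeed, the first $n+1$ coefficients of $\prod_l(1-z_lT)^{-1}$ are bounded by this binomial coefficient. So all points of these blocks satisfy $|t_k|\le2g+1$ for $k\le g$. By (4.1), the number of such integer points is at most

$$(4g+3)^g\,q^{g(g+1)/4}.\tag{4.6}$$

Hence these blocks contribute $o(1)$. The whole argument is unchanged when $a_1,\dots,a_j$ are fixed. ∎

## 5. Proof of Theorem 1.1

### 5.1. Moments over a block

In this section $a$ is either uniform on a block or Haar distributed on $\widehat{\mathbb Z}^g$. All estimates are uniform in the block. In both cases the following holds.

$(**)$ Let $M\le2^{g/5}$. Given $a_1,\dots,a_{g-n}$, each residue class of the last $n$ coordinates modulo $M$ has probability $(1+O(2^{-g/30}))M^{-n}$.

In particular, up to this factor, $h$ is uniformly distributed modulo any ideal that contains $M$ and a monic polynomial of degree at most $n$.

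Let $y$ be as in Lemma 3.5. Call a set $\Sigma$ of maximal ideals *balanced* if its members have norm at most $y$, and for each prime $\ell$ it contains all or none of the ideals of norm $\ell$. Put $\nu_\Sigma=\prod_{\mathfrak m\in\Sigma}\nu_{\mathfrak m}$. Then $\nu_\Sigma\le L_\Sigma G_\Sigma$, where

$$L_\Sigma=\prod\Big(1-\frac{\chi(\mathfrak m)}{N\mathfrak m}\Big)^{-1},\qquad G_\Sigma=\prod\frac{M_{\mathfrak m}}{M^0_{\mathfrak m}}.$$

Both products run over the $\mathfrak m\in\Sigma$ with $h\in\mathfrak m\ne(p,x)$.

**Lemma 5.1.** *For balanced $\Sigma$ we have $\mathbb EL_\Sigma^4\le C$.*

*Proof.* Let $L_\ell$ be the part of $L_\Sigma$ above $\ell$. By the Cauchy–Schwarz inequality, it suffices to bound the eighth moments of the products over $\ell\le g/10$ and over $\ell>g/10$.

Expand $L_\ell^8=\sum_{u\mid h}\beta(u)$ over the squarefree monic divisors of $h\bmod\ell$. The function $\beta$ is multiplicative. On an irreducible polynomial belonging to $\mathfrak m\in\Sigma$ it equals $8\chi(\mathfrak m)/N+O(N^{-2})$, and on the other irreducible polynomials it is $0$.

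Since $h$ has at most $g$ factors, the terms with $\deg u>n$ contribute at most

$$\ell^{-n/2}\prod_{\mathfrak m\ni h,\ \mathfrak m\mid\ell}(1+CN^{-1/2})\le\ell^{-n/2}e^{C\sqrt g}\le e^{-cg}.$$

Suppose first that the last $n$ coordinates are exactly uniform modulo $\ell$. Then, by (2.2),

$$\mathbb EL_\ell^8=\prod_{\mathfrak m\in\Sigma,\ \mathfrak m\mid\ell}\Big(1+\frac{8\chi(\mathfrak m)}{N^2}+O(N^{-3})\Big)+O(e^{-cg})=1+O(\ell^{-2}).$$

The product of the primes up to $g/10$ is at most $2^{g/5}$. So $(**)$ and the Chinese remainder theorem settle the first range.

For the second range, let $r_\ell$ be the number of roots of $h$ in $\mathbb F_\ell$. Then

$$\sum_{\ell>g/10}\log L_\ell\le C+2\sum_{g/10<\ell\le y}\frac{r_\ell}\ell,\qquad\sum_{g/10<\ell\le y}\frac1\ell\le C.$$

By Jensen's inequality it suffices to bound $\mathbb Ee^{Cr_\ell}$ for each $\ell$. This bound follows from $r_\ell\le g$ and from $\Pr(r_\ell\ge j)\le2/j!$ for $j\le n$. ∎

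Call $\mathfrak m\ni h$ *special* if $m\ge2$ or $\chi(\mathfrak m)=0$. Only special ideals contribute to $G_\Sigma$.

**Lemma 5.2.** *For balanced $\Sigma$ we have $\mathbb EG_\Sigma^4\le C$. Consequently $\mathbb E\nu_\Sigma^2\le C$.*

*Proof.* Let $u_\ell\in\mathbb F_\ell[x]$ be the product of $\phi^{m}$ over the special ideals $(\ell,\phi)\in\Sigma$. We first show that

$$\Pr(\deg u_\ell\ge d)\le C\ell^{-cd}\qquad(d\ge1).\tag{5.1}$$

Consider the monic $u\in\mathbb F_\ell[x]$ all of whose simple irreducible factors divide $D$. By the Euler product, the sum of $\ell^{-2\deg u/3}$ over these $u$ is bounded uniformly in $\ell$.

The irreducible factors of $u_\ell$ have degree $O(\log g)$. So if $\deg u_\ell\ge d$ and $d\le n/2$, then $h\bmod\ell$ is divisible by such a $u$ with $d\le\deg u\le n$. This has probability $O(\ell^{-d/3})$. Since $\deg u_\ell\le g$, we obtain (5.1) for all $d$.

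Let $N_0\ge32$ be a large constant. By Proposition 3.4(3), the ideals of norm at least $N_0$ contribute at most

$$\exp\Big(C\sum_\ell\frac{\deg u_\ell}{\max(\ell,N_0)}\Big)$$

to $G_\Sigma$. Apply Jensen's inequality with the weights $1/(\ell\sqrt{\log\ell})$, which are summable over the primes. The eighth moment of this contribution is then at most

$$\sup_\ell\ \mathbb E\exp\Big(\frac{C\ell\sqrt{\log\ell}}{\max(\ell,N_0)}\deg u_\ell\Big).$$

For large $N_0$, the coefficient of $\deg u_\ell$ is at most $\frac c2\log\ell$ for every $\ell$, with $c$ as in (5.1). So this moment is bounded.

There remain finitely many ideals of norm below $N_0$. For each of them, $(**)$ and $\mu\le m\le g$ give

$$\Pr(m\ge j)\le C2^{-cj},\qquad\Pr(\mu\ge j)\le C2^{-cj^2}.$$

The second bound holds because $\mathfrak m^j$ has index $N^{j(j+1)/2}$. For every $T>0$ we have $(Cm)^{T\mu}\le\exp(\mu^{3/2}+T^3\log^3(Cm))$. So the bound in Proposition 3.4(2) has bounded moments of every order. Hölder's inequality completes the proof. ∎

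### 5.2. Calculation of the mean

Let $\Sigma(X)$ be the set of maximal ideals of norm at most $X$, and put $\nu=\nu_{\Sigma(y)}$.

**Lemma 5.3.** *The mean of $\nu$ over a block is $1+o(1)$.*

*Proof.* Fix $X\ge\max(p,32)$, and let $\Sigma\supset\Sigma(X)$ be balanced. For $\mathfrak m\ni h$ of norm greater than $X$, Proposition 3.4 gives

$$\log\nu_{\mathfrak m}=\frac{\chi(\mathfrak m)}N+O\Big(\frac1{N^2}+\frac mN1_{\text{special}}\Big).$$

We have $\Pr(m\ge j)\le2N^{-j}$ for $j\le\sqrt g$. So the error term has mean $O(N^{-3})$ if $\chi(\mathfrak m)\ne0$, and $O(N^{-2})$ otherwise. These means are summable over $\mathfrak m$. The absolute value of the main term has mean $O(N^{-2})$, which is summable over the ideals whose norm is not prime.

The main terms for the ideals of norm $\ell$ add up to $X_\ell/\ell$, say. For exactly uniform residues, the $X_\ell$ are pairwise independent, with mean $-1/\ell$ and variance at most $1$. By $(**)$, the sum of $X_\ell/\ell$ over $\ell>X$ has second moment $O(1/X)+o(1)$.

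Thus $\nu_\Sigma/\nu_{\Sigma(X)}$ is close to $1$ with high probability. Together with Lemma 5.2, this gives

$$\lim_{X\to\infty}\ \limsup_{g\to\infty}\ \sup_\Sigma\ \mathbb E|\nu_\Sigma-\nu_{\Sigma(X)}|=0.\tag{5.2}$$

For Haar measure, take $\Sigma$ to be the set of ideals of norm at most $y$ above the primes $\ell\le X$. The omitted ideals above these primes contribute a factor $1+O(Xg/y)$. So $\nu_\Sigma$ has Haar mean $1+o(1)$ by Corollary 3.2. For a block, take $\Sigma=\Sigma(y)$.

By (5.2), it remains to compare the two means of $\nu_{\Sigma(X)}$ for fixed $X$. The function $\nu_{\mathfrak m}$ depends only on the ideal generated by $h$ in the completion of $\mathbb Z[x]$ at $\mathfrak m$. It is locally constant where the Weierstrass polynomial is admissible, and this is an open set of full measure in the completion.

So, outside a set of arbitrarily small probability, $\nu_{\Sigma(X)}$ is determined by $h$ modulo a fixed ideal of finite index. By $(**)$, its two laws differ by $o(1)$ in total variation. By Lemma 5.2, its two means differ by $o(1)$. ∎

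### 5.3. Exceptional polynomials

Give each point of a block $B$ the weight $\omega^+(B)$. By Proposition 4.1 the total weight is bounded.

**Lemma 5.4.**

1. *The $a\in\Omega\cap\mathbb Z^g$ with $h_a$ reducible have total weight $o(1)$.*
2. *Fix $\ell_0\ge2$. The $a$ for which no prime $\ell>\ell_0$ divides $\mathrm{Res}(h,D)$ exactly once have total weight $o(1)$.*
3. *The $a\in\mathcal W$ with $w_K>2$ have total weight $O(g^{-10})$.*

*Proof.* (1) Let $j\le g/2$ be the degree of a factor of $h$. By (4.6) applied to both factors, there are at most $g^{Cg}q^{g(g+1)/4-j(g-j)/2}$ such $h$. By Lemma 4.2, the degrees $j\ge\log^2g$ contribute weight $o(1)$.

There are $\exp(O(\log^4g))$ possible factors of smaller degree. Each of them divides a proportion at most $1/H$ of the polynomials in a block.

(2) Let $\ell\nmid2q$ be a prime modulo which $q$ is a square. Then $\mathrm{Res}(h,D)=h(2\sqrt q)h(-2\sqrt q)$ in $\mathbb Z_\ell$, and the two factors are asymptotically independent and uniform modulo $\ell^2$. So $\ell$ divides the resultant exactly once with limiting probability $2\ell^{-1}(1-1/\ell)^2$.

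These events are asymptotically independent for any fixed finite set of such primes, and their probabilities have divergent sum.

(3) If $w_K>2$, then $K=K^+(\zeta)$, where $\zeta$ has order $4$ or odd prime order at most $2g+1$. So $D/(\zeta-\bar\zeta)^2$ is a square in $K^+$. Hence $\mathrm{Res}(h,D)$ is $\pm1$ or $\pm\ell'$ times a square, for a prime $\ell'\le2g+1$.

Fix one of these $O(g)$ square classes. Each prime $\ell\ne\ell'$ as in (2) with $11\le\ell\le g/10$ excludes it with probability at least $1/3$. By $(**)$, the class has probability at most $\exp(-cg/\log g)$. ∎

### 5.4. End of the proof

By Proposition 4.1 and Lemma 5.3,

$$\sum_{a\in\mathbb Z^g}\omega(a)\nu(a)\longrightarrow\Theta(q).$$

The terms with $p\mid a_g$ vanish. By Lemma 5.2 and the Cauchy–Schwarz inequality, a set of total weight $\epsilon$ contributes $O(\sqrt\epsilon)$ to this sum.

So by Lemma 5.4(1) and (2), we may restrict the sum to $\mathcal W$ and insert the factor $e(a)$. Proposition 2.1 and Lemma 3.5 now give Theorem 1.1(1).

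The group $\mathrm{Aut}(A,\lambda)$ consists of roots of unity of $K$. It has order $2$ when $w_K=2$, and order $O(g^2)$ in every case. By Lemma 5.4(3), the classes with $w_K>2$ have mass $O(g^{-5}q^{g(g+1)/2})$. This proves Theorem 1.1(2). ∎

## 6. Frobenius traces and groups of rational points

*Proof of Theorem 1.2.* By the last paragraph, we may weight the points of $\mathcal S_g(q)$ by their masses.

For (1), repeat Section 5.4 with the blocks on which $(a_1,\dots,a_j)=b$, using the second assertion of Proposition 4.1.

For (2), put $\mathfrak m_1=(\ell,x-q-1)$. If $(A,\lambda)$ corresponds to $(\Lambda,\xi)$, then

$$A(\mathbb F_q)[\ell^\infty]\simeq\Lambda_{\mathfrak m_1}/(F-1)\Lambda_{\mathfrak m_1}.$$

Define $\nu'_{\mathfrak m_1}$ like $\nu_{\mathfrak m_1}$, but keep in $M_{\mathfrak m_1}$ only the lattices for which this quotient is isomorphic to $G$. If $h\notin\mathfrak m_1$, put $\nu'_{\mathfrak m_1}=1$ when $G$ is trivial and $\nu'_{\mathfrak m_1}=0$ otherwise. Put $\nu'_{\mathfrak m}=\nu_{\mathfrak m}$ for all other $\mathfrak m$.

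The proof of Proposition 2.1 gives the same formula, with $\nu'$ in place of $\nu$, for the mass of the varieties with $A(\mathbb F_q)[\ell^\infty]\simeq G$. The factor $e(a)$ is again at most $2$. It equals $1$ if an odd prime other than $\ell$ divides $\mathrm{Res}(h,D)$ exactly once.

By the proof of Lemma 3.1(1), the Haar mean of $\prod_{\mathfrak m\mid\ell}\nu'_{\mathfrak m}$ is

$$\pi_g=\Pr(\mathrm{coker}(\gamma-1)\simeq G).$$

We have $0\le\nu'_{\mathfrak m_1}\le\nu_{\mathfrak m_1}$, and $\nu'_{\mathfrak m_1}$ is locally constant on admissible polynomials. So the proof of Lemma 5.3 shows that $\nu'_{\Sigma(y)}$ has mean $\pi_g+o(1)$ on every block. The argument of Section 5.4 then gives the mass $(\Theta(q)\pi_g+o(1))\,q^{g(g+1)/2}$, as required. ∎

**Question 6.1.** We have not treated simple abelian varieties that are not ordinary. Is their mass also asymptotic to a constant times $q^{g(g+1)/2}$? Our method would require an analogue of Proposition 3.4 at the ideal $(p,x)$.
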